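# Ground states of the disordered ferromagnet in a half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wehr and Woo proved that first-passage percolation on the half-plane has no bigeodesics. Equivalently, the planar disordered ferromagnet has a unique ground state above a wall of minus spins. We prove this uniqueness in every dimension, for all nondegenerate i.i.d. positive couplings and with no moment condition. We then weaken the couplings at the wall. For weak disorder in dimensions $d\ge4$, we show that any weakening, however small, binds the interface to the wall. Thus the depinned phase predicted in two dimensions is absent. The proof rests on a superexponential bound for the height of the Dobrushin interface, which improves the stretched exponential bound of Bassan, Gilboa and Peled in this regime.

## 1. Introduction

The disordered ferromagnet is the Ising model on $\mathbb Z^d$ with independent positive couplings. At zero temperature its interfaces are minimal cuts for random edge capacities, and they serve as a model for domain walls in impure magnets [12]. When $d=2$ these cuts are the geodesics of first-passage percolation, and nonconstant ground states correspond to bigeodesics [16].

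In the full space the set of ground states depends on the dimension. A recent preprint [17] rules out bigeodesics in the plane for continuous weights under a moment condition. In any dimension, Wehr and Wasielak [20] exclude nonconstant ground states that are covariant under all translations. On the other hand, Bassan, Gilboa and Peled [3] construct nonconstant ground states for $d\ge4$ and concentrated couplings. Bovier and Külske [5] had earlier treated a solid-on-solid approximation.

The half-space has been understood only for $d=2$. Wehr and Woo [21] showed that the half-plane has no bigeodesics when the weights are continuous with finite mean, and Auffinger, Damron and Hanson [1] removed the moment condition. Both proofs use the planar ordering of paths. To our knowledge the question has remained open for all $d\ge3$. In view of [3], it cannot in general be answered by excluding interfaces from the whole space.

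A related question comes from the theory of wetting. Suppose the couplings at the wall are reduced, so that the wall attracts the interface. For $d=2$, Kardar [13] predicted that bulk disorder detaches the interface unless the attraction exceeds a positive threshold; see also [14]. Such a threshold was established for solvable last-passage models by Baik and Rains [2]. Rigorous work in higher dimensions concerns thermal interfaces, either without disorder [4, 6] or with disorder on the wall alone [7, 11].

In this paper we settle the half-space question in all dimensions. We also determine the threshold for weak disorder in dimensions $d\ge4$: it is zero. The harmonic crystal over a base of dimension at least three behaves in the same way [4].

Our methods have some limits. All results are at zero temperature. We do not determine the threshold for $d=3$ or for strong disorder. We also do not know the optimal power in the height bound (1.1) below.

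### 1.1. Outline of the paper

The remainder of this section fixes notation and states the theorems. Section 2 proves uniqueness in the half-space. Section 3 bounds the height of the Dobrushin interface, and Section 4 uses that bound to show that an attractive wall binds. Appendix A constructs the largest ground state, and Appendix B contains a coarse-graining lemma.

### 1.2. Definitions

Let $d\ge2$ and $m=d-1$. We write a site as $(x,j)\in\mathbb Z^m\times\mathbb Z$ and call $x$ its *column* and $j$ its *level*. An edge is either *vertical*, of the form $\{(x,j),(x,j+1)\}$, or *lateral*, of the form $\{(x,j),(x+\mathbf e_i,j)\}$ with $1\le i\le m$. In both cases its *base* is $x$. The couplings $J=(J_e)$ are i.i.d. with a law $\nu$ on $(0,\infty)$.

We identify a spin configuration with its set $S$ of plus sites, and write $\partial S$ for the edge boundary of $S$. For finite $V\subset\mathbb Z^d$, put
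$$J_V(S)=\sum_{e\in\partial S:\ e\cap V\ne\varnothing}J_e .$$
The set $S$ is *minimal in $V$* if $J_V(S)\le J_V(S')$ whenever $S\triangle S'\subset V$. It is a *ground state of $\mathbb Z^d$* if it is minimal in every finite set.

Let $\mathbb H_t=\{(x,j):j>t\}$. A *ground state of $\mathbb H_t$* is a set $S\subset\mathbb H_t$ that is minimal in every finite $V\subset\mathbb H_t$. Thus level $t$ is a wall of minus spins. The edges between levels $t$ and $t+1$ are the *wall edges*. The empty set is always a ground state. There is also a largest ground state $G_t$, which is constructed in Appendix A.

For $\lambda\in[0,1]$, let $G^\lambda$ be the largest ground state of $\mathbb H_0$ when the couplings of the wall edges are multiplied by $\lambda$. The *contact density* is
$$\rho(\lambda)=\mathbb P\big((0,1)\in G^\lambda\big).$$

### 1.3. Main results

#### 1.3.1. Arbitrary coupling distributions

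**Theorem 1.1.** *Let $d\ge2$ and suppose that $\nu$ is not a point mass. With probability one, the empty set is the only ground state of $\mathbb H_0$.*

**Remark 1.2.** The hypotheses cannot be weakened. If $\nu$ is a point mass, then $\mathbb H_0$ is itself a ground state. If zero couplings have positive probability, some spins are isolated and may take either sign.

A ground state of $\mathbb Z^d$ that is contained in $\mathbb H_t$ is a ground state of $\mathbb H_t$. Lattice symmetries and spin flip therefore give the following statement, which applies in particular to the ground states of [3].

**Corollary 1.3.** *Under the same assumptions, almost surely every nonconstant ground state of $\mathbb Z^d$ has spins of both signs in every half-space bounded by a hyperplane orthogonal to a coordinate axis.*

#### 1.3.2. Weak disorder in dimensions $d\ge4$

For the next two theorems we assume

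**(W)** $d\ge4$ and $\nu([1,1+\delta])=1$, where $0<\delta\le\delta_0$.

Here $\delta_0\le1/4$ is a small constant depending only on $d$. Atoms are allowed.

**Theorem 1.4.** *Assume* (W). *Then $\rho(\lambda)>0$ for every $\lambda\in[0,1)$. If $\nu$ is not a point mass, then also $\mathbb P(v\in G^\lambda)\to0$ as $\lambda\uparrow1$, for each site $v$.*

So for nondegenerate $\nu$ the wetting transition is continuous and occurs exactly at $\lambda=1$.

For a finite box $\Lambda\subset\mathbb Z^m$, let $\Omega$ be the family of sets $S$ for which $S\triangle\mathbb H_0$ is a finite subset of $\Lambda\times\mathbb Z$. Let $\Lambda^+=\Lambda+\{-1,0,1\}^m$, and let $W_J(S)$ be the total coupling of the edges of $\partial S$ with base in $\Lambda^+$. A *Dobrushin minimizer* is a minimizer of $W_J$ over $\Omega$.

**Theorem 1.5.** *Assume* (W). *There is $c=c(d)>0$ such that, for every box $\Lambda$ and every site $(x,j)$, with $\ell=\max\{j,1-j\}$,*
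$$\mathbb P\big((x,j)\in S\triangle\mathbb H_0\text{ for some Dobrushin minimizer }S\big)\le\exp\big(-c\,\delta^{-2}\ell^{\alpha}\big),\tag{1.1}$$
*where $\alpha=(d-1)(d-3)/(d-2)\ge3/2$.*

**Remark 1.6.** Theorem 1.7 of [3] gives the power $(d-3)/(d-2)$, and the authors remark that it is probably not optimal. Their theorem covers more coupling laws than (W) and tracks the dependence on $d$. What we need for Theorem 1.4 is a power larger than one.

## 2. Uniqueness in the half-space

We compare the half-spaces $\mathbb H_0$ and $\mathbb H_{-1}$. Their largest ground states have the same energy per column. If $G_0$ is nonempty, we use the extra level to lower its energy and reach a contradiction. A comparison of translated half-planes, followed by a modification argument, is also used in [1, Section 4] to prove coalescence of geodesics.

### 2.1. Heavy edges

To avoid moment conditions we go around large couplings, as in [8, 18]. Fix $K$ with $\mathbb P(J_e>K)\le1/(4d)$, and call $e$ *heavy* if $J_e>K$. Let $\mathcal C(v)$ be the set of sites joined to $v$ by heavy paths, including $v$. The expected number of self-avoiding heavy paths of length $r$ from $v$ is at most $2^{-r}$. In particular, $\mathbb E|\mathcal C(v)|\le2$.

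For finite $R\subset\mathbb H_t$, let $\widehat R$ consist of $R$ and all sites joined to $R$ by heavy paths within $\mathbb H_t$. An *exit edge* is an edge from $\widehat R$ to $\mathbb H_t\setminus\widehat R$. Let $\partial^{\rm in}R$ be the set of sites of $R$ with a neighbor in $\mathbb H_t\setminus R$. Every exit edge has coupling at most $K$. Moreover,
$$\widehat R\setminus R\text{ and the inner endpoints of exit edges lie in }\bigcup_{v\in\partial^{\rm in}R}\mathcal C(v).\tag{2.1}$$

A random set is *periodic* if it is a measurable function of $J$ that commutes with the translations in $(N\mathbb Z)^m\times\{0\}$, for some $N\ge1$. A periodic set $S$ is *full* if $\max_x\mathbb P((x,j)\notin S)\to0$ as $j\to\infty$. Define
$$\eta_h(S)=\max_x\mathbb E\,\#\{e:\ e\text{ has an endpoint in }\mathcal C((x,h))\text{ and }e\not\subset S\}.$$
If $S$ is full, then
$$\eta_h(S)\to0\qquad\text{as }h\to\infty.\tag{2.2}$$
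This follows from dominated convergence, on indexing the edges by their position relative to $(x,h)$ and using $\mathbb E|\mathcal C(v)|\le2$.

### 2.2. Energy per column

Let $w_x(S)$ be the total coupling of the edges of $\partial S$ with base $x$. For periodic $S$, put
$$\mathcal E(S)=N^{-m}\sum_{x\in[0,N)^m}\mathbb E\,w_x(S).$$
Let $\mathcal E_h(S)$ be the same quantity counting only edges whose endpoints have level at most $h$. Then $\mathcal E_h(S)\uparrow\mathcal E(S)$. The sets $G_t$ are periodic with $N=1$, and $\mathcal E(G_t)$ does not depend on $t$.

**Lemma 2.1.** *We have $\mathcal E(G_t)<\infty$. If $G_t$ is full and $S\subset\mathbb H_t$ is periodic and full, then $\mathcal E(G_t)\le\mathcal E(S)$.*

*Proof.* Take $R=[0,n)^m\times(t,h]$. The set $\partial^{\rm in}R$ consists of $n^m$ sites at level $h$ and at most $2m(h-t)n^{m-1}$ others.

Let $S\subset\mathbb H_t$, and compare $G_t$ with the set that equals $S$ on $\widehat R$ and $G_t$ elsewhere. Let $I$ be the set of edges that meet $\widehat R$ and are not exit edges. Minimality gives
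$$\sum_{e\in I\cap\partial G_t}J_e\le\sum_{e\in I\cap\partial S}J_e+KZ,\tag{2.3}$$
where $Z$ counts the exit edges whose inner endpoint lies in $G_t\triangle S$.

The left side is at least $Y_n$, the total coupling of the edges of $\partial G_t$ with base in $[0,n-1)^m$ and both levels at most $h$. Note that $\mathbb EY_n=(n-1)^m\mathcal E_h(G_t)$.

First take $S=\varnothing$. By (2.1), $\mathbb EZ\le4d\,|\partial^{\rm in}R|$. Taking expectations in (2.3) and letting $n\to\infty$ gives $\mathcal E_h(G_t)\le4dK$ for every $h$. This proves the first statement.

For the second, we may assume $\mathcal E(S)<\infty$. By (2.1),
$$\mathbb EZ\le n^m\big(\eta_h(G_t)+\eta_h(S)\big)+O(n^{m-1}).$$
Let $A_n$ be the event that every column meeting $\widehat R$ lies in $[-\sqrt n,n+\sqrt n]^m$. The path count in Section 2.1 gives $\mathbb P(A_n)\to1$. On $A_n$, the first term on the right of (2.3) is at most the sum of $w_x(S)$ over that box.

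The variables $Y_n/(n-1)^m$ are averages of identically distributed integrable variables, so they are uniformly integrable. Multiply (2.3) by $\mathbf 1_{A_n}$, take expectations and let $n\to\infty$. This gives
$$\mathcal E_h(G_t)\le\mathcal E(S)+K\big(\eta_h(G_t)+\eta_h(S)\big).$$
Now let $h\to\infty$ and use (2.2). ∎

Let $a$ be the infimum of the support of $\nu$.

**Lemma 2.2.** *Suppose that $\nu$ is not a point mass and $\mathbb P(G_0\ne\varnothing)>0$. Then $G_0$ is full and $\mathcal E(G_0)>a$.*

*Proof.* By Lemma A.2, the sets $G_t$ increase as $t\to-\infty$. Their union $G$ is a ground state of $\mathbb Z^d$, and it commutes with all translations.

We first show that $G$ is constant, by an energy comparison of the kind used in [20]. Let $R$ be a cube of side $n$, and form $\widehat R$ in $\mathbb Z^d$. Comparing $G$ with $G\setminus\widehat R$, as in (2.3), shows that the edges of $\partial G$ inside $R$ have expected total coupling $O(n^{d-1})$. By translation invariance and positivity of the couplings, $\partial G=\varnothing$ almost surely.

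Since $G\supset G_0$, ergodicity gives $G=\mathbb Z^d$ almost surely. Hence
$$\mathbb P((0,j)\in G_0)=\mathbb P((0,0)\in G_{-j})\to1\qquad\text{as }j\to\infty,$$
and $G_0$ is full.

It follows that almost surely every column contains a vertical edge of $\partial G_0$. So $w_x(G_0)\ge a$ for all $x$. Suppose $\mathcal E(G_0)=a$. Then almost surely $\partial G_0$ has no lateral edges, and each of its vertical edges has coupling $a$. Thus $G_0$ is a union of whole levels, and all the vertical edges just below its lowest level have coupling $a$. This has probability zero, because $\nu(\{a\})<1$. ∎

### 2.3. Proof of Theorem 1.1

Every ground state of $\mathbb H_0$ is contained in $G_0$. Assume for a contradiction that $\mathbb P(G_0\ne\varnothing)>0$.

Take $R=[0,k)^m\times[0,h]$ and form $\widehat R$ in $\mathbb H_{-1}$. Define the following random variables:

- $Y$ is the total coupling of the edges of $\partial G_0$ with both endpoints in $R$;
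- $Z$ is the number of exit edges whose outer endpoint is not in $G_0$;
- $b$ is the number of sites of $\widehat R$ at level $0$;
- $X$ is the total coupling of the $b$ edges joining those sites to level $-1$.

Replacing $G_0$ by $G_0\cup\widehat R$ lowers the energy by at least $Y-KZ-X$.

**Claim 2.3.** *For suitable $h$ and $k$, we have $\mathbb P(Y-KZ-X>0)>0$.*

To prove the claim, fix $h$ and let $k\to\infty$. By (2.1),
$$\begin{aligned}
\mathbb EY&\ge(k-1)^m\mathcal E_h(G_0),\\
\mathbb EZ&\le k^m\eta_h(G_0)+O(k^{m-1}),\\
\mathbb Eb&\le k^m(1+\varepsilon_h)+O(k^{m-1}).
\end{aligned}$$
Here $\varepsilon_h$ is the expected number of sites of $\mathcal C((0,h))$ at level $0$, which tends to $0$ as $h\to\infty$. By Lemma 2.2 and (2.2), we can choose $h$ and then $k$ so that $\mathbb E[Y-KZ-ab]>0$. In particular, $Y-KZ>ab$ with positive probability.

The objects $Y$, $Z$ and $\widehat R$ depend only on the couplings of edges with both endpoints in $\mathbb H_{-1}$. Given those couplings, $X$ is a sum of $b$ independent variables with law $\nu$. Its conditional essential infimum is therefore $ab$, and the claim follows.

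Now choose $L$ so that the event
$$A=\{Y-KZ-X>0\}\cap\{\widehat R\subset[-L,L]^m\times\mathbb Z\}$$
has positive probability, and set $N=2L+3$. For each $z\in(N\mathbb Z)^m$ at which the translate of $A$ occurs, add to $G_0$ the set $\widehat{R+(z,0)}$. Call the result $S$. It is periodic, full and contained in $\mathbb H_{-1}$.

No edge meets two of the added sets, so the energy savings add. Therefore
$$\mathcal E(S)\le\mathcal E(G_0)-N^{-m}\,\mathbb E\big[(Y-KZ-X)\mathbf 1_A\big]<\mathcal E(G_0)=\mathcal E(G_{-1}).$$
The set $G_{-1}$ is full, so this contradicts Lemma 2.1. ∎

## 3. Heights of Dobrushin interfaces

In this section we assume (W), so $m\ge3$. Constants $c$ and $C$ depend only on $d$. By translating $\Lambda$, it suffices to prove (1.1) for $x=0$.

Dobrushin minimizers exist and are finite in number. Indeed, suppose $S\in\Omega$ agrees with $\mathbb H_0$ on some level. Making it agree on all levels further out on that side can only lower the energy, and does so strictly if $S$ changes. Once this is done, each level on which $S$ and $\mathbb H_0$ differ contains a lateral edge of $\partial S$. So the energy bounds the height.

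We will remove parts of the interface and shift the couplings to match. This method, together with the coarse graining in Appendix B, is that of Bassan, Gilboa and Peled [3], who adapted arguments of Ding and Zhuang [9] and of Fisher, Fröhlich and Spencer [10]. The larger power in (1.1) comes from Proposition 3.2. It shows that a deviation of height $\ell$ creates an excess area of order $\ell^m$, rather than $\ell$.

### 3.1. Defects

A subset of $\mathbb Z^m$ will be called *connected* if it is connected by steps of $\ell^\infty$-length one. The word *neighbor* always refers to nearest neighbors. For $f:\mathbb Z^m\to\mathbb Z$, let $\mathrm{TV}(f)$ be the sum of $|f(x)-f(y)|$ over unordered pairs of neighbors.

Fix $S\in\Omega$ and write $S_x=\{j:(x,j)\in S\}$. Let $b_x(S)\ge1$ be the number of edges of $\partial S$ with base $x$. The *excess* of $A\subset\mathbb Z^m$ is
$$\mathrm{ex}(A)=\sum_{x\in A}\big(b_x(S)-1\big).$$

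Let $D\subset\Lambda^+$ be the set of columns $x$ such that either $S_x$ is not a half-line, or $S_x\ne S_y$ for some neighbor $y$. We call the connected components of $D$ *defects*. They are a variant of Dobrushin's walls [19].

Columns outside $D$ have zero excess. Each column in $D$ contains at least three vertical edges of $\partial S$, or contains an endpoint of a lateral one. Hence every union $U$ of defects satisfies
$$|U|\le2\,\mathrm{ex}(U).\tag{3.1}$$

**Lemma 3.1.** *Let $f:\mathbb Z^m\to\mathbb Z$ be finitely supported, with $f(x)=f(y)$ whenever $x,y$ are neighbors and $S_x=S_y$. For each defect $F$ there is a finitely supported $f_F:\mathbb Z^m\to\mathbb Z$ such that, for neighbors $x,y$,*
$$f_F(y)-f_F(x)=\big(f(y)-f(x)\big)\mathbf 1_{\{x,y\in F\}}.\tag{3.2}$$
*Moreover, $f=\sum_Ff_F$.*

*Proof.* If $f$ differs at two neighbors, then both lie in $D$. All points of $D$ on a unit square belong to the same defect. So on each unit square the right side of (3.2) is either the gradient of $f$ or zero, and it sums to zero around the square. It is therefore the gradient of a function on $\mathbb Z^m$. That function is constant outside a large box, and we normalize the constant to be zero. Finally, $f$ and $\sum_Ff_F$ are finitely supported and have the same gradient. ∎

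Put
$$c_0=\tfrac12(2d)^{-d},\qquad\kappa=(2+2^m/c_0)^{-1}.$$
For $A\subset\mathbb Z^m$, let $U(A)$ be the union of the defects that meet $A$. Define
$$M(S)=\max\big\{\mathrm{ex}(U(A)):\ A\text{ finite and connected},\ 0\in A,\ \kappa|A|\le\mathrm{ex}(U(A))\big\},$$
with $M(S)=0$ if there is no such $A$.

For any finite connected $A\ni0$, we have $\mathrm{ex}(A)\le\mathrm{ex}(U(A))\le\max\{M(S),\kappa|A|\}$. Consequently,
$$\sum_{x\in A}b_x(S)\le M(S)+2|A|.\tag{3.3}$$

### 3.2. Lower bound on $M$

**Proposition 3.2.** *Let $S$ be a Dobrushin minimizer with $(0,j)\in S\triangle\mathbb H_0$, and let $\ell=\max\{j,1-j\}$. Then $M(S)\ge c_0\ell^m$.*

*Proof.* We begin with a lattice form of the density estimate for minimal surfaces. Write $P=S\triangle\mathbb H_0$. Let $Q_r$ be the $\ell^\infty$-ball of radius $r$ about $(0,j)$, and put $v_r=|P\cap Q_r|$. The cube $Q_{\ell-1}$ lies either in $\mathbb H_0$ or in its complement. So the sites of $P\cap Q_{\ell-1}$ all have the same spin, and the other sites of the cube have the opposite spin.

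Fix $r\le\ell-2$. Let $\beta_r$ be the number of edges from $P\cap Q_r$ to $P\setminus Q_r$. A site outside $Q_r$ has at most one neighbor in $Q_r$, so $\beta_r\le v_{r+1}-v_r$.

The remaining edges of $\partial(P\cap Q_r)$ belong to $\partial S$. Flipping the spins in $P\cap Q_r$ gives another element of $\Omega$. By minimality, these remaining edges number at most $(1+\delta)\beta_r\le2\beta_r$. The isoperimetric inequality in $\mathbb Z^d$ now gives $2d\,v_r^{(d-1)/d}\le3\beta_r$, and so
$$v_{r+1}\ge v_r+v_r^{(d-1)/d}.$$
By concavity, $(1+u)^{1/d}\ge1+u/(2d)$ for $0\le u\le1$. Thus $v_{r+1}^{1/d}\ge v_r^{1/d}+1/(2d)$. Since $v_0=1$,
$$|P\cap Q_{\ell-1}|\ge(\ell/2d)^d.\tag{3.4}$$

Next we convert this volume into excess. Let $B=(-\ell,\ell)^m\cap\mathbb Z^m$. Call a defect $F$ *relevant* if $B$ is not contained in the unbounded nearest-neighbor component of $\mathbb Z^m\setminus F$. Let $U$ be the union of the relevant defects.

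For each level $i$, apply Lemma 3.1 to $f^i(x)=\mathbf 1_{\{(x,i)\in P\}}$, and let $g^i$ be the sum of $f^i_F$ over relevant $F$. The other terms $f^i_F$ vanish on $B$, so $g^i=f^i$ on $B$. Also, $\tau_i:=\mathrm{TV}(g^i)$ is the number of lateral edges of $\partial S$ at level $i$ with base in $U$. Hence $\sum_i\tau_i\le\mathrm{ex}(U)$.

By the isoperimetric inequality in $\mathbb Z^m$, the support of $g^i$ has at most $\tau_i^{m/(m-1)}$ points. Therefore
$$\sum_{x\in B}f^i(x)\le\min\big\{|B|,\tau_i^{m/(m-1)}\big\}\le|B|^{1/m}\tau_i\le2\ell\,\tau_i.$$
Summing over $i$ and using (3.4), we get $\mathrm{ex}(U)\ge c_0\ell^m$.

A relevant defect $F$ either meets $B$ or surrounds it. In the second case it meets both halves of the first coordinate axis. Being connected, it then contains a point $r\mathbf e_1$ with $0<r\le|F|$.

So the connected set $A=B\cup\{r\mathbf e_1:0\le r\le|U|\}$ satisfies $U(A)\supset U$. By (3.1),
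$$|A|\le(2\ell)^m+|U|\le\kappa^{-1}\mathrm{ex}(U).$$
Thus $A$ is admissible in the definition of $M(S)$, and $M(S)\ge\mathrm{ex}(U)\ge c_0\ell^m$. ∎

### 3.3. Upper bound on $M$

**Proposition 3.3.** *If $\delta_0$ is small enough, then for every integer $n\ge1$,*
$$\mathbb P\big(M(S)=n\text{ for some Dobrushin minimizer }S\big)\le\exp\big(-c\,\delta^{-2}n^{(m-2)/(m-1)}\big).$$

#### 3.3.1. Shifting the couplings

Let $\Omega_n$ be the family of $S\in\Omega$ such that
$$\sum_{x\in A}b_x(S)\le n+2|A|\qquad\text{for all finite connected }A\ni0.$$
This family is deterministic and contains $\mathbb H_0$. Put $\Phi(J)=\inf_{S\in\Omega_n}W_J(S)$.

For $s:\mathbb Z^m\to\mathbb Z$, define shifted couplings by
$$J^s_e=J_{e+s(x)\mathbf e_d},\qquad x\text{ the base of }e.$$
For fixed $s$, this permutes the couplings having a given base, so $J^s$ has the law of $J$.

Let $\mathcal T_n$ be the set of finitely supported $s:\mathbb Z^m\to\mathbb Z$ with the following two properties:

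1. $\mathrm{TV}(s)\le n$;
2. there is a connected set $\Gamma\ni0$, with $|\Gamma|\le(2+\kappa^{-1})n$, that contains every pair of neighbors at which $s$ differs.

**Lemma 3.4.** *If a Dobrushin minimizer $S$ has $M(S)=n\ge1$, then $\Phi(J)-\Phi(J^s)\ge n/2$ for some $s\in\mathcal T_n$.*

*Proof.* By (3.3), $S\in\Omega_n$, and so $\Phi(J)=W_J(S)$. Let $A$ attain the maximum defining $M(S)$, and write $U=U(A)$. Define the height function
$$\varphi(x)=|\{j\ge1:j\notin S_x\}|-|\{j\le0:j\in S_x\}|.$$
If $S_x$ is a half-line, then $S_x=\{j>\varphi(x)\}$. In general, $|\varphi(x)-\varphi(y)|\le|S_x\triangle S_y|$.

Using Lemma 3.1, let $s$ be the sum of $\varphi_F$ over the defects $F\subset U$. Then $\mathrm{TV}(s)\le\mathrm{ex}(U)=n$. The set $\Gamma=A\cup U$ and (3.1) show that $s\in\mathcal T_n$. The complement of the box $\Lambda$ is nearest-neighbor connected and $\varphi$ vanishes on it, so $s=0$ off $\Lambda$.

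Define $S'\in\Omega$ by
$$S'_x=\begin{cases}\{j:j>\varphi(x)-s(x)\},&x\in U,\\ S_x-s(x),&x\notin U.\end{cases}$$
Consider neighbors $x$ and $y$.

- If both are in $U$, then $\varphi-s$ takes the same value at both. So $S'_x=S'_y$.
- If $x\in U$ and $y\notin U$, then $y\notin D$. So $S_x=S_y$ is a half-line and $s(x)=s(y)$. Again $S'_x=S'_y$.
- If neither is in $U$, then $s(x)=s(y)$. The lateral boundary edges between the two columns are translated by $-s(x)$.

It follows that $b_x(S')=1$ for $x\in U$. For $x\notin U$, translation by $-s(x)\mathbf e_d$ maps the edges of $\partial S$ with base $x$ bijectively onto those of $\partial S'$ with base $x$. It also carries their $J$-couplings to the same $J^s$-couplings.

In particular, $b_x(S')\le b_x(S)$ for all $x$, so $S'\in\Omega_n$. Finally, by (3.1),
$$\Phi(J)-\Phi(J^s)\ge W_J(S)-W_{J^s}(S')\ge\sum_{x\in U}\big(b_x(S)-1-\delta\big)\ge(1-2\delta)n\ge n/2.\qquad∎$$

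#### 3.3.2. Concentration

We use Talagrand's inequality in the following form [15, Corollary 4.10]. Let $Y$ be a finite vector of independent variables taking values in an interval of length $\delta$. Let $\Psi$ be convex or concave, and $L$-Lipschitz for the Euclidean norm. Then
$$\mathbb P\big(|\Psi(Y)-\mathrm{med}\,\Psi(Y)|\ge u\big)\le4\exp\big(-u^2/(4\delta^2L^2)\big).\tag{3.5}$$

**Lemma 3.5.** *If $s=s'$ outside a finite connected set $A\ni0$, then for $u>0$,*
$$\mathbb P\big(|\Phi(J^s)-\Phi(J^{s'})|>2u\big)\le8\exp\left(-\frac{u^2}{4\delta^2(n+2|A|)}\right).$$

*Proof.* Condition on the couplings with base outside $A$. On those edges $J^s=J^{s'}$. Thus $\Phi(J^s)$ and $\Phi(J^{s'})$ are values of one function $\Psi$ at two vectors indexed by the edges with base in $A$. Each of these vectors has i.i.d. entries of law $\nu$.

The function $\Psi$ is an infimum of affine functions. By the definition of $\Omega_n$, each of them has at most $n+2|A|$ nonzero coefficients, all equal to one. So $\Psi$ is concave and $\sqrt{n+2|A|}$-Lipschitz.

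Apply (3.5) to both vectors, with the same median. To reduce to finitely many variables, do this first for the minimum over a finite subfamily of $\Omega_n$, and then let the subfamily increase to $\Omega_n$. ∎

#### 3.3.3. Proof of Proposition 3.3

Lemma B.1 associates to each $s\in\mathcal T_n$ a sequence $s=s_0,s_1,\dots,s_{k_*+1}=0$, where $2^{k_*}\le Cn^{1/(m-1)}$. For each $k\le k_*$, the number of possible pairs $(s_k,s_{k+1})$ is at most
$$\exp\big(C(k+1)4^{-k}n\big)\le\exp\big(C2^{-3k/2}n\big).\tag{3.6}$$
The two members of a pair agree outside a connected set that contains $0$ and has at most $C2^kn$ points.

Put
$$u_k=c_1n\big(2^{-k/4}+2^{-(k_*-k)/4}\big),$$
where the absolute constant $c_1>0$ is small enough that $\sum_{k\le k_*}2u_k<n/2$. By Lemma 3.5, each fixed pair satisfies
$$\mathbb P\big(|\Phi(J^{s_k})-\Phi(J^{s_{k+1}})|>2u_k\big)\le8\exp\Big(-c\,\delta^{-2}n\big(2^{-3k/2}+2^{-k_*}2^{(k_*-k)/2}\big)\Big).$$
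When $\delta_0$ is small, the first term in the exponent absorbs (3.6). So the probability that some pair at some scale exceeds its bound is at most
$$\sum_{k=0}^{k_*}8\exp\big(-c\,\delta^{-2}n2^{-k_*}2^{(k_*-k)/2}\big)\le\exp\big(-c'\delta^{-2}n^{(m-2)/(m-1)}\big),$$
after decreasing $\delta_0$ again.

Outside this event, telescoping gives $|\Phi(J)-\Phi(J^s)|<n/2$ for all $s\in\mathcal T_n$. Lemma 3.4 completes the proof. ∎

### 3.4. Proof of Theorem 1.5

By Proposition 3.2, the event in (1.1) implies that some Dobrushin minimizer has $M(S)\ge c_0\ell^m$. Sum the bound of Proposition 3.3 over integers $n\ge c_0\ell^m$. For small $\delta_0$, the sum is at most
$$\exp\big(-c\,\delta^{-2}\ell^{m(m-2)/(m-1)}\big).$$
Since $m=d-1$, the power of $\ell$ equals $\alpha$. ∎

## 4. Binding by a weak attraction

We now prove Theorem 1.4. We cut off a Dobrushin minimizer by a wall at depth $h$. The cost is controlled by the number of plus sites at level $-h$. The reward is proportional to their number at level $1-h$, and Theorem 1.5 makes the reward larger for some $h$.

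Assume (W), fix $\lambda\in[0,1)$ and take $\Lambda=[0,n)^m$. Let $E_\lambda(n)$ be the expected minimum of $W_J(S)$ over $S\in\Omega$ with $S\subset\mathbb H_0$, when the couplings of the wall edges are multiplied by $\lambda$. Define $E_1(n)$ in the same way, with the original couplings. The minima are attained, as in Section 3. Whenever we need to select a minimizer, we take the first in a fixed enumeration of $\Omega$.

**Lemma 4.1.** *If $\rho(\lambda)=0$, then $E_1(n)\le E_\lambda(n)+o(n^m)$.*

*Proof.* Let $T$ be a minimizer for the parameter $\lambda$. Using $T$ as a competitor for the parameter $1$ gives
$$E_1(n)\le E_\lambda(n)+2\,\mathbb E\,\#\{x\in\Lambda^+:(x,1)\in T\}.$$

Fix $r\ge1$, and suppose that $V=(x+[-r,r]^m)\times[1,r]$ lies in $\Lambda\times\mathbb Z$. Then $T$ is minimal in $V$ for the modified couplings. By Lemma A.2, $T$ is contained in the set $G_0^V$ formed with those couplings.

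The probability that $(x,1)\in G_0^V$ does not depend on $x$, and it decreases to $\rho(\lambda)=0$ as $r\to\infty$. Only $O(rn^{m-1})$ columns of $\Lambda^+$ fail the condition on $V$. Let $n\to\infty$ and then $r\to\infty$. ∎

**Lemma 4.2.** *We have $\displaystyle\liminf_{n\to\infty}n^{-m}\big(E_\lambda(n)-E_1(n)\big)<0$.*

*Proof.* Let $S$ be a Dobrushin minimizer in $\Lambda$. It minimizes over a larger family than the one defining $E_1(n)$, so $\mathbb EW_J(S)\le E_1(n)$. Let $N_j$ be the number of $x\in\Lambda$ with $(x,j)\in S$.

For $h\ge0$, let $S^h$ equal $S\cap\mathbb H_{-h}$ over $\Lambda$ and equal $\mathbb H_{-h}$ over all other columns. We evaluate its energy with the wall at level $-h$ and the wall couplings multiplied by $\lambda$. There are three changes that can matter:

- Near the sides of $\Lambda\times\mathbb Z$, the energy increases by at most $C(h+1)n^{m-1}$.
- Over $\Lambda$, the only new boundary edges join levels $-h$ and $1-h$. There are at most $N_{-h}$ of them, and each has coupling at most $2$.
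- Exactly $N_{1-h}$ wall edges over $\Lambda$ belong to $\partial S^h$. The factor $\lambda$ lowers the coupling of each by at least $1-\lambda$.

The law of $J$ is invariant under vertical translation. Hence
$$E_\lambda(n)\le E_1(n)+2\,\mathbb EN_{-h}-(1-\lambda)\,\mathbb EN_{1-h}+C(h+1)n^{m-1}.\tag{4.1}$$

Pass to a subsequence along which $n^{-m}\mathbb EN_j$ converges, say to $p_j$, for every $j\le1$. By Theorem 1.5,
$$p_1>0\qquad\text{and}\qquad p_{-h}\le\exp\big(-c\,\delta^{-2}(h+1)^\alpha\big)\quad\text{for }h\ge0.$$

If $2p_{-h}\ge(1-\lambda)p_{1-h}$ held for all $h\ge0$, then we would have
$$p_{-h}\ge p_1\Big(\frac{1-\lambda}2\Big)^{h+1}\qquad\text{for all }h\ge0.$$
This is impossible because $\alpha>1$. So $2p_{-h}<(1-\lambda)p_{1-h}$ for some $h$, and (4.1) with this $h$ proves the lemma. ∎

*Proof of Theorem 1.4.* Lemmas 4.1 and 4.2 together give $\rho(\lambda)>0$.

Now suppose that $\nu$ is not a point mass. Fix couplings for which the conclusion of Theorem 1.1 holds. Suppose that $v\in G^{\lambda_i}$ along some sequence $\lambda_i\uparrow1$. A subsequence of these sets converges site by site. Minimality in a finite set passes to the limit, so the limit is a ground state of $\mathbb H_0$ for the original couplings, and it contains $v$. This contradicts Theorem 1.1.

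Therefore $\mathbf 1_{\{v\in G^\lambda\}}\to0$ almost surely as $\lambda\uparrow1$, and bounded convergence finishes the proof. ∎

## Appendix A: The largest ground state

The facts in this appendix are standard, and they hold for any nonnegative couplings. Checking one edge at a time gives
$$J_V(S\cup S')+J_V(S\cap S')\le J_V(S)+J_V(S').\tag{A.1}$$
So if two sets agree off $V$ and are minimal in $V$, their union is minimal in $V$. For each prescribed configuration off $V$, there is therefore a largest minimal set.

**Lemma A.1.** *Let $S$ be minimal in $V$, and let $S'$ be the largest minimal set for its own configuration off $V$. If $S\setminus V\subset S'\setminus V$, then $S\subset S'$.*

*Proof.* The set $S\cap S'$ agrees with $S$ off $V$, so $J_V(S\cap S')\ge J_V(S)$. By (A.1), $J_V(S\cup S')\le J_V(S')$. Thus $S\cup S'$ is minimal in $V$ and agrees with $S'$ off $V$. It must equal $S'$. ∎

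For finite $V\subset\mathbb H_t$, let $G_t^V$ be the largest set that is minimal in $V$ and agrees with $\mathbb H_t$ off $V$.

**Lemma A.2.**

1. *Every $S\subset\mathbb H_t$ that is minimal in $V$ is contained in $G_t^V$.*
2. *As $V\uparrow\mathbb H_t$, the sets $G_t^V$ decrease to the largest ground state $G_t$ of $\mathbb H_t$.*
3. *We have $G_t\subset G_{t-1}$.*

*Proof.* Part 1 is a case of Lemma A.1. It implies that $G_t^V$ decreases in $V$ and contains every ground state of $\mathbb H_t$. Minimality in a finite set passes to the limit, which gives part 2.

For part 3, let $V\subset\mathbb H_{t-1}$ be finite and put $V'=V\cap\mathbb H_t$. The set $G_{t-1}^V$ is the largest set minimal in $V'$ for its own configuration off $V'$. Also $G_t\setminus V'\subset G_{t-1}^V$. Lemma A.1 gives $G_t\subset G_{t-1}^V$, and we let $V\uparrow\mathbb H_{t-1}$. ∎

The construction shows that $G_t$ is a measurable function of the couplings of edges meeting $\mathbb H_t$. It commutes with horizontal translations, and $G_t$ has the law of $G_0+t\mathbf e_d$.

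## Appendix B: Coarse graining of shifts

We give the version of the coarse graining of [10, 3] used in Section 3. Partition $\mathbb Z^m$ into the *$k$-cubes* $2^kz+[0,2^k)^m$, where $z\in\mathbb Z^m$. For $s\in\mathcal T_n$, let $s_k$ be the function that equals, on each $k$-cube, the smallest median of $s$ on that cube. It is integer-valued and finitely supported, and $s_0=s$.

**Lemma B.1.** *There are $C=C(d)$ and $k_*=k_*(n,d)\ge0$, with $2^{k_*}\le Cn^{1/(m-1)}$, such that the following hold.*

1. *For every $s\in\mathcal T_n$, we have $s_{k_*+1}=0$.*
2. *For $k\le k_*$, the set $\{s_k:s\in\mathcal T_n\}$ has at most $\exp(C(k+1)4^{-k}n)$ elements.*
3. *For every $s\in\mathcal T_n$ and every $k$, the set $\{s_k\ne s_{k+1}\}$ lies in a connected set that contains $0$ and has at most $C2^kn$ points.*

*Proof.* Write $r=2^k$. Let $Q$ be a $k$-cube, or the union of two $k$-cubes sharing a face. Let $\mathrm{TV}(s;Q)$ be the variation of $s$ over pairs of neighbors in $Q$. Joining two points of $Q$ by changing one coordinate at a time gives
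$$\sum_{x,y\in Q}|s(x)-s(y)|\le Cr^{m+1}\,\mathrm{TV}(s;Q).\tag{B.1}$$
A median minimizes the sum of absolute deviations. So for each $k$-cube $Q$,
$$\sum_{x\in Q}|s(x)-s_k(x)|\le Cr\,\mathrm{TV}(s;Q).\tag{B.2}$$

Let $Q,Q'$ be $k$-cubes sharing a face. The triangle inequality, (B.1) and (B.2) give
$$|s_k(Q)-s_k(Q')|\le Cr^{1-m}\,\mathrm{TV}(s;Q\cup Q').$$
Sum over all such pairs of cubes. The total is an integer, so it is at most
$$t_k:=\lfloor C_1nr^{1-m}\rfloor$$
for a constant $C_1=C_1(d)\ge1$. Let $k_*$ be the largest $k$ with $t_k\ge1$. Then $s_{k_*+1}$ is constant and finitely supported, which proves part 1.

For part 2, note that $s_k$ is determined by its nonzero jumps between adjacent $k$-cubes. There are at most $t_k$ of them. Let $\Gamma$ be as in the definition of $\mathcal T_n$. If $s_k(Q)\ne s_k(Q')$, then $s$ is not constant on $Q\cup Q'$, so this union meets $\Gamma$.

Choose a walk from $0$ that visits all of $\Gamma$ in at most $2|\Gamma|\le Cn$ steps. List the pairs $(Q,Q')$ carrying a jump in the order in which the walk first meets them. Starting from the origin, the successive displacements in this list, measured in units of $r$, have total length at most
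$$C(n/r+t_k)\le Cr^{m-2}t_k.$$
The number of vectors in $\mathbb Z^q$ with $\ell^1$-norm at most $R$ is at most $(2e(1+R/q))^q$. So there are at most $\exp(C(k+1)t_k)$ possible lists. For each list there are at most $\exp(Ct_k)$ choices of the jumps, since their absolute values sum to at most $t_k$. As $m\ge3$, we have $t_k\le C_14^{-k}n$, and part 2 follows.

For part 3, sum (B.2) over all cubes, at scales $k$ and $k+1$. This gives $|\{s_k\ne s_{k+1}\}|\le C2^kn$. The set $\{s_k\ne s_{k+1}\}$ is a union of $k$-cubes. Each of them lies in a $(k+1)$-cube on which $s$ is not constant, and which therefore meets $\Gamma$. The union of $\Gamma$ with these $(k+1)$-cubes is connected, contains $0$, and has at most $|\Gamma|+2^m|\{s_k\ne s_{k+1}\}|\le C2^kn$ points. ∎
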